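\documentclass[a4paper,11pt]{amsart}

\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}
\usepackage[british]{babel}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{ex}[defn]{Example}
\theoremstyle{plain}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{cor}[defn]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[defn]{Remark}

\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\gp}[1]{\langle \overline{#1} \rangle}
\newcommand{\lev}{\leq_{\mathrm{v}}}

\title{Conjugates of quasiconvex subgroups of biautomatic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
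\subjclass[2020]{20F10, 20F65, 68Q45}
\keywords{Biautomatic groups, quasiconvex subgroups, Thompson's group $F$}

\begin{document}

\begin{abstract}
We prove that no quasiconvex subgroup of a biautomatic group is conjugate to a subgroup of infinite index in itself. Applied to centralisers, this shows that Thompson's group $F$ does not embed in any biautomatic group. The same holds for the Houghton groups $H_n$ with $n \geq 3$. The proof constructs a conjugation-invariant dimension for rational subsets, which drops on passing to a quasiconvex subgroup of infinite index.
\end{abstract}
\maketitle

\section{Introduction}

A group is biautomatic if it has a regular language of normal forms whose paths move only a bounded distance when either endpoint is moved by one step; see Section~\ref{ssec:biauto} and \cite{epstein}. The study of subgroups of such groups began with S.~M.~Gersten and H.~B.~Short \cite{gersten-short}, who showed that polycyclic subgroups are virtually abelian and that the Baumslag--Solitar groups $BS(p,q)$ with $|p| \neq |q|$ do not occur. Building on work of I.~J.~Leary and A.~Minasyan \cite{leary-minasyan}, M.~Valiunas \cite{valiunas} added a further restriction: the commensurator of a finitely generated abelian subgroup induces only finitely many abstract commensurations of it. All of these obstructions come from finitely generated abelian subgroups. Little is known beyond them. For instance, a question going back to Gersten and Short asks whether a biautomatic group can have an abelian subgroup that is not finitely generated.

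A natural test case is \emph{Thompson's group} $F$, the group of piecewise linear homeomorphisms of $[0,1]$ with finitely many breakpoints, all dyadic, and with slopes in $2^{\Z}$ \cite{cfp}. It contains a free abelian group of infinite rank, yet it is torsion-free, of type $F_\infty$ \cite{brown-geoghegan} and has quadratic Dehn function \cite{guba}. None of the criteria above applies to it. V.~S.~Guba and M.~V.~Sapir \cite{guba-sapir} found a regular set of normal forms for $F$ and asked whether it is automatic. Languages of geodesics and of near-geodesics in the standard generators were excluded in \cite{belk,hauze}, while $F$ does have a weaker structure which uses a counter \cite{elder-taback}. These results concern languages on $F$ itself, and give no information about groups containing $F$. We settle the problem of whether such a group can be biautomatic.

\begin{thm} \label{thm:F}
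Every homomorphism from $F$ to a biautomatic group has abelian image. In particular, no biautomatic group contains a copy of $F$.
\end{thm}

Thus Thompson's groups $T$ and $V$, the Brin--Thompson groups, the braided Thompson group $BV$ and the Lodha--Moore groups, all of which contain $F$, do not embed in biautomatic groups either. We derive Theorem~\ref{thm:F} from a general property of quasiconvex subgroups, which are defined in Section~\ref{ssec:rational}.

\begin{thm} \label{thm:main}
Let $(Y,\cL)$ be a biautomatic structure for a group $G$, let $H \leq G$ be an $\cL$-quasiconvex subgroup, and let $g \in G$. If $H \cap gHg^{-1}$ has finite index in $gHg^{-1}$, then it has finite index in $H$. In particular, $H$ is not conjugate to a subgroup of infinite index in $H$.
\end{thm}

For hyperbolic groups, the last assertion follows from a theorem of M.~Mihalik and W.~Towle \cite{mihalik-towle}. Since centralisers of finite sets are always quasiconvex, Theorem~\ref{thm:main} gives a purely algebraic restriction on arbitrary subgroups of biautomatic groups.

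\begin{cor} \label{cor:centr}
Let $\Gamma$ be a subgroup of a biautomatic group, let $K \leq \Gamma$ be finitely generated, and let $g \in \Gamma$ satisfy $gKg^{-1} \leq K$. Then $C_\Gamma(K)$ has finite index in $C_\Gamma(gKg^{-1})$.
\end{cor}

To see this, let $G \geq \Gamma$ be biautomatic. The subgroup $H = C_G(gKg^{-1})$ is quasiconvex by Theorem~\ref{thm:gs} below, and $g^{-1}Hg = C_G(K) \leq H$. So $C_G(K)$ has finite index in $H$ by Theorem~\ref{thm:main}, and it remains to intersect both groups with $\Gamma$.

Theorem~\ref{thm:F} now follows quickly. For an interval $I$, write $F_I$ for the group of elements of $F$ that are the identity outside $I$. Let $K = F_{[1/2,1]}$. This group is isomorphic to $F$, so it is finitely generated and has trivial centre \cite{cfp}. If $g \in F$ sends $[1/2,1]$ onto $[3/4,1]$, then $gKg^{-1} = F_{[3/4,1]} \leq K$. The infinite group $F_{[1/2,3/4]}$ centralises $gKg^{-1}$, and it meets $C_F(K)$ trivially because it lies in $K$. By Corollary~\ref{cor:centr}, no homomorphism from $F$ to a biautomatic group is injective. Every proper quotient of $F$ is abelian \cite[Theorem~4.3]{cfp}, which proves Theorem~\ref{thm:F}.

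The corollary also applies to some elementary amenable groups. The Houghton group $H_n$ consists of the permutations of a disjoint union of $n$ rays $R_1,\ldots,R_n$ (copies of $\Z_{\geq 0}$) that are eventually translations on each ray. In $H_3$, let $K$ be the pointwise stabiliser of $R_3$. It is a copy of $H_2$, and is generated by a shift and a transposition. Choose $p \in R_1$ and $g \in H_3$ with $g(R_3) = R_3 \cup \{p\}$. Then $gKg^{-1} \leq K$, and the transpositions $(p\ r)$ with $r \in R_3$ centralise $gKg^{-1}$. They lie in distinct cosets of the centraliser of $K$, since that centraliser fixes $p$. Hence $H_n$ does not embed in a biautomatic group for any $n \geq 3$.

Our starting point is the method of \cite{valiunas}. There, centralisers are used to replace a given abelian subgroup by a quasiconvex one. The normal forms of the latter are split into pieces $U_0V_1^*U_1 \cdots V_r^*U_r$, following W.~D.~Neumann and M.~Shapiro \cite{neumann-shapiro}. From these pieces one extracts an asymptotic invariant, a polyhedral function, which conjugation must preserve because it changes normal forms only by a bounded amount. We carry out this scheme for all quasiconvex subgroups. The monoids $V_i^*$ are replaced by monoids of loops in an automaton, and the invariant becomes a finite list $\delta(H)$ of their growth rates.

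For hyperbolic groups, a single growth rate already detects quasiconvex subgroups of infinite index \cite{dfw}. This fails in a product of a free group with $\Z$, so slowly growing directions have to be recorded too. The main difficulty is to separate these from directions that merely lie inside a faster one. Lemma~\ref{lem:dense}, which we use for this, is close in spirit to the arguments with components of maximal growth and loop semigroups in \cite{gmm,gtt}.

We do not answer the question of Gersten and Short. Finite generation of $K$ is needed in our proof of Corollary~\ref{cor:centr}, and for this reason the method does not exclude $\Z \wr \Z$. It also does not apply to overgroups that are only automatic.

Section~\ref{sec:prelim} collects background on biautomatic structures and automata. Section~\ref{sec:cells} introduces cells, which play the role of polyhedral cones, and Section~\ref{sec:dim} uses them to define $\delta$. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}.

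\section{Preliminaries} \label{sec:prelim}

For subgroups $A,B$ of a group, we write $A \lev B$ if $A \cap B$ has finite index in $A$. This relation is transitive. It is unchanged if $A$ and $B$ are conjugated by the same element, or replaced by subgroups of finite index.

\subsection{Biautomatic groups} \label{ssec:biauto}

Let $Y$ be a finite symmetric generating set of a group $G$, and let $|g|_Y$ denote word length. A word $U \in Y^*$ has length $|U|$ and value $\ov{U} \in G$. Its prefix of length $\min\{t,|U|\}$ is denoted by $U(t)$. For $M \subseteq Y^*$, the subgroup generated by the values of the words in $M$ is denoted by $\gp{M}$.

\begin{defn}
A \emph{biautomatic structure} for $G$ is a pair $(Y,\cL)$, where $\cL \subseteq Y^*$ is a regular language mapping onto $G$, for which there is a constant $\kappa_0$ with the following property. If $U,V \in \cL$ and $\ov{V} = x\ov{U}y$ with $x,y \in Y \cup \{1\}$, then $\big| \ov{V(t)}^{-1} x \ov{U(t)} \big|_Y \leq \kappa_0$ for all $t \geq 0$. The structure has \emph{uniqueness} if $\cL \to G$ is a bijection.
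\end{defn}

By \cite[Theorem~2.5.1]{epstein}, uniqueness can always be arranged by passing to a regular sublanguage. The next lemma is standard.

\begin{lem} \label{lem:ft}
Let $(Y,\cL)$ be a biautomatic structure with uniqueness, and let $a,b \in G$. There is an integer $\kappa \geq 0$ such that, whenever $U,V \in \cL$ and $\ov{V} = a\ov{U}b$, we have $\big| \ov{V(t)}^{-1} a \ov{U(t)} \big|_Y \leq \kappa$ for all $t$, and $\big| |U|-|V| \big| \leq \kappa$.
\end{lem}

\begin{proof}
The first bound follows by multiplying by one generator at a time. It confines $\ov{V(t)}$ to a ball of bounded radius for $|U| \leq t \leq |V|$. If $|V|-|U|$ were large, two of these prefixes would have the same value and lead to the same state of an automaton for $\cL$. Deleting the subword between them would contradict uniqueness. The same argument bounds $|U|-|V|$.
\end{proof}

\subsection{Rational subsets and quasiconvex subgroups} \label{ssec:rational}

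A subset $X \subseteq G$ is \emph{rational} if the language $\cL_X := \{ U \in \cL \mid \ov{U} \in X \}$ is regular. A subgroup $H$ is \emph{$\cL$-quasiconvex} if the values of all prefixes of words in $\cL_H$ lie within a bounded distance of $H$. Quasiconvexity clearly survives passing to a sublanguage.

\begin{thm}[{\cite[Theorem~2.2 and Proposition~4.3]{gersten-short}}] \label{thm:gs}
Let $(Y,\cL)$ be a biautomatic structure for $G$. A subgroup of $G$ is $\cL$-quasiconvex if and only if it is rational. The centraliser of any finite subset of $G$ has these properties. \qed
\end{thm}

From now on we fix a group $G$ and a biautomatic structure $(Y,\cL)$ with uniqueness. Finite unions and intersections of rational sets are rational. So is $aXb$ if $X$ is rational and $a,b \in G$. Indeed, by Lemma~\ref{lem:ft} the pairs $(U,V) \in \cL \times \cL$ with $\ov{V} = a\ov{U}b$ are recognised by a synchronous two-tape automaton, and such a relation takes regular languages to regular languages \cite[Section~1.4]{epstein}.

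\subsection{Loop monoids} \label{ssec:loops}

By an \emph{automaton for} a non-empty rational set $X$ we mean a deterministic finite state automaton accepting $\cL_X$, with partially defined transitions, in which every state lies on the path of some accepted word. All automata below are of this kind. For an accepted word $U$, let $q_U(t)$ be the state reached after reading $U(t)$.

A \emph{component} of an automaton is a strongly connected component of its underlying directed graph. It is \emph{non-trivial} if it contains an edge. The times at which $q_U(t)$ lies in a given component form an interval.

\begin{defn}
A \emph{loop monoid} is a set $N \subseteq Y^*$ which contains a non-empty word and consists of the labels of all closed paths at some vertex of a finite $Y$-labelled directed graph. The labelling need not be deterministic. The \emph{growth rate} of $N$ is
\[
\lambda(N) := \limsup_{n \to \infty} |N \cap Y^n|^{1/n} \geq 1.
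\]
\end{defn}

If a state $q$ of an automaton lies in a non-trivial component, we write $M_q$ for the loop monoid at $q$. There are words $P,S$ with $PM_qS \subseteq \cL$. By uniqueness, distinct words of $M_q$ therefore have distinct values.

We need one result from symbolic dynamics. The \emph{edge shift} of a finite directed graph is the space of its bi-infinite paths. A \emph{subshift} is a closed shift-invariant subset. Its \emph{entropy} is the logarithm of the growth rate of the number of paths of length $n$ that occur in its elements.

\begin{thm}[see {\cite[Corollary~4.4.9]{lind-marcus}}] \label{thm:entropy}
Let $\Sigma$ be the edge shift of a finite strongly connected directed graph. Every non-empty proper subshift of $\Sigma$ has strictly smaller entropy than $\Sigma$. \qed
\end{thm}

\begin{ex} \label{ex:one}
Let $G = F(x,y) \times \langle z \rangle$, where $F(x,y)$ is free of rank two and $\langle z \rangle \cong \Z$. Let $\cL$ consist of the words $Wz^n$, where $W$ is a freely reduced word in $x,y$ and $n \in \Z$. An automaton for $G$ has a start state and one state $q_s$ for each possible last letter $s$. Its non-trivial components are $\{q_z\}$, $\{q_{z^{-1}}\}$ and $\{ q_{x^{\pm 1}},q_{y^{\pm 1}} \}$. We have $\lambda(M_{q_z}) = 1$, whereas $\lambda(M_{q_x}) = 3$ and $\gp{M_{q_x}} = F(x,y)$. Both $\cL$ and $\cL_{F(x,y)}$ have on the order of $3^n$ words of length $n$, although $F(x,y)$ has infinite index in $G$.
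\end{ex}

\section{Geometry of cells} \label{sec:cells}

Throughout this section $\fA$ is a fixed automaton. We first show that a submonoid of $M_q$ either grows more slowly than $M_q$ or generates almost the same subgroup. Say that a loop monoid $N \subseteq M_q$ is \emph{dense} in $M_q$ if for every $W \in M_q$ there are $P,S \in M_q$ with $PWS \in N$.

\begin{lem} \label{lem:dense}
A loop monoid $N \subseteq M_q$ is dense in $M_q$ if and only if $\lambda(N) = \lambda(M_q)$. In that case $\gp{N}$ has finite index in $\gp{M_q}$.
\end{lem}

\begin{proof}
Suppose that $N$ is defined by a graph with $m$ vertices. Any subword of a word of $N$ can be extended to a word of $N$ by adding fewer than $m$ letters at each end. For a prefix, it suffices to add them on the right. In particular, if $N$ is dense then $\lambda(M_q) \leq \lambda(N)$, and so equality holds.

Now let $\Sigma$ be the edge shift of the component of $q$. Every path in this component extends by a bounded amount to a closed path at $q$, and closed paths at $q$ are determined by their labels. So $\Sigma$ has entropy $\log \lambda(M_q)$. The bi-infinite concatenations of closed paths at $q$ labelled by words of $N$ generate a subshift $\Sigma' \subseteq \Sigma$ of entropy at least $\log \lambda(N)$. If $\lambda(N) = \lambda(M_q)$, then $\Sigma' = \Sigma$ by Theorem~\ref{thm:entropy}. Every closed path at $q$ is then a subpath of a closed path at $q$ labelled by a word of $N$. Thus $N$ is dense.

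Finally, let $N$ be dense, and suppose that $A := \gp{N}$ has infinite index in $B := \gp{M_q}$. The set of cosets
\[
\mathcal{E} := \{ A\ov{P} \mid P \in M_q \text{ is a prefix of a word of } N \} \subseteq A \backslash B
\]
is finite by the first paragraph. For each $E \in A \backslash B$ there is a word $W \in M_q$ with $E\ov{W} \notin \mathcal{E}$. Otherwise $\{ E\ov{W} \mid W \in M_q \}$ would be a finite set which is mapped into itself, and hence onto itself, by the value of each word of $M_q$. It would then be $B$-invariant, which is impossible as $B$ is transitive on the infinite set $A \backslash B$.

Write $\mathcal{E} = \{ E_1,\ldots,E_s \}$, and choose $W_1,\ldots,W_s \in M_q$ successively so that $E_j \ov{W_1 \cdots W_j} \notin \mathcal{E}$ for each $j$. By density, $PW_1 \cdots W_sS \in N$ for some $P,S \in M_q$. Then $A\ov{P} = E_j$ for some $j$. But $PW_1 \cdots W_j \in M_q$ is also a prefix of a word of $N$, so $E_j \ov{W_1 \cdots W_j} \in \mathcal{E}$, a contradiction.
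\end{proof}

\begin{defn}
A \emph{direction} is a pair $(D,\lambda)$, where $D \leq G$ and $\lambda \geq 1$. We write $(D,\lambda) \preceq (D',\lambda')$ if $D \lev D'$ and either
\begin{enumerate}
\item $\lambda < \lambda'$; or
\item $\lambda = \lambda'$ and $D' \lev D$.
\end{enumerate}
\end{defn}

The relation $\preceq$ is transitive. If $d \preceq d'$ but $d' \not\preceq d$, then the growth rate of $d$ is strictly smaller than that of $d'$.

\begin{lem} \label{lem:component}
Let $U$ be an accepted word whose path visits a non-trivial component $\Delta$. Choose $t$ with $q := q_U(t) \in \Delta$, and set
\[
D(U,\Delta) := \ov{U(t)} \, \gp{M_q} \, \ov{U(t)}^{-1}, \qquad \lambda(\Delta) := \lambda(M_q).
\]
Then the direction $d(U,\Delta) := (D(U,\Delta),\lambda(\Delta))$ does not depend on $t$.
\end{lem}

\begin{proof}
Let $t < t'$ be two such times, with states $q$ and $q'$. Write $U(t') = U(t)W$, and let $W'$ label a path from $q'$ to $q$. Then $WM_{q'}W' \subseteq M_q$ and $W'M_qW \subseteq M_{q'}$, so the growth rates agree. Since $WW' \in M_q$, the first inclusion gives $\ov{W} \gp{M_{q'}} \ov{W}^{-1} \leq \gp{M_q}$. Since $W'W \in M_{q'}$, the second gives $\ov{W}^{-1} \gp{M_q} \ov{W} \leq \gp{M_{q'}}$. So the subgroups agree as well.
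\end{proof}

\begin{defn} \label{defn:cell}
A \emph{cell} $C$ in $\fA$ consists of an accepted word $U$, its \emph{base word}, and a possibly empty sequence of \emph{phases} $(t_1,N_1),\ldots,(t_r,N_r)$. Here $0 \leq t_1 \leq \cdots \leq t_r \leq |U|$, each state $q_i := q_U(t_i)$ lies in a non-trivial component, and $N_i \subseteq M_{q_i}$ is a loop monoid. The $i$th phase has direction $d_i = (D_i,\lambda_i)$, where
\[
D_i := \ov{U(t_i)} \, \gp{N_i} \, \ov{U(t_i)}^{-1}, \qquad \lambda_i := \lambda(N_i).
\]
The cell is \emph{reduced} if $d_i \not\preceq d_{i+1}$ and $d_{i+1} \not\preceq d_i$ for $1 \leq i < r$. It is \emph{saturated} if $N_i = M_{q_i}$ for all $i$. Its \emph{type} is the list $\lambda_1,\ldots,\lambda_r$, rearranged in non-increasing order.
\end{defn}

A \emph{word of} $C$ is obtained from $U$ by inserting some $W_i \in N_i$ at position $t_i$ for each $i$, in order. Every such word is accepted, ends at the same state as $U$, and has value
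\begin{equation} \label{eq:value}
k_1 \cdots k_r \ov{U}, \qquad \text{where } k_i = \ov{U(t_i)} \, \ov{W_i} \, \ov{U(t_i)}^{-1} \in D_i.
\end{equation}
We write $\ov{C}$ for the set of these values. We say that the $i$th phase \emph{lies in} the component $\Delta$ containing $q_i$. By Lemma~\ref{lem:dense}, we then have
\begin{equation} \label{eq:below}
d_i \preceq d(U,\Delta).
\end{equation}

Types are ordered lexicographically, a proper initial segment of a list being smaller than the list itself. Thus a type strictly increases if we add one entry $\lambda$ and remove any number of entries smaller than $\lambda$. The next lemma is our only way of increasing types.

\begin{lem} \label{lem:insert}
Let $C$ be a reduced cell whose base word $U$ visits a non-trivial component $\Delta$, and let $d = d(U,\Delta)$. Suppose that
\begin{enumerate}
\item \label{it:slow} every phase of $C$ lying in $\Delta$ has growth rate smaller than $\lambda(\Delta)$; and
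\item \label{it:nbr} $d \not\preceq d_j$ whenever the $j$th phase is the last one before $U$ enters $\Delta$, or the first one after $U$ leaves $\Delta$.
\end{enumerate}
Then there is a reduced cell of strictly larger type, obtained from $C$ by deleting some phases and adding one phase $(t,M_q)$ with $q = q_U(t) \in \Delta$.
\end{lem}

\begin{proof}
Delete all phases lying in $\Delta$, if there are any, and add $(t,M_q)$ in their place. The new phase has direction $d$. Suppose that it has a left neighbour, with direction $d_j$, so that $d \not\preceq d_j$. If $d_j \preceq d$, then $\lambda_j < \lambda(\Delta)$, and we delete this neighbour too. The next left neighbour, if there is one, again satisfies $d \not\preceq d_{j-1}$: otherwise $d_j \preceq d \preceq d_{j-1}$, although $C$ is reduced. We may therefore continue until the new phase either has no left neighbour or is incomparable with it. Do the same on the right.

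The resulting cell is reduced. Every deleted phase had growth rate smaller than $\lambda(\Delta)$, so the type has strictly increased.
\end{proof}

\begin{prop} \label{prop:max}
Among the types of reduced cells in $\fA$ there is a largest one, denoted by $\delta(\fA)$. It is the type of a saturated reduced cell.
\end{prop}

\begin{proof}
Call a phase lying in $\Delta$ \emph{full} if its growth rate is $\lambda(\Delta)$. If the $i$th phase is full, then \eqref{eq:below} gives $d(U,\Delta) \preceq d_i$. In a reduced cell, a full phase is therefore the only phase in its component. Indeed, otherwise one of its neighbours would lie in $\Delta$, and we would have $d_{i \pm 1} \preceq d(U,\Delta) \preceq d_i$.

Let $C$ be a reduced cell with a phase that is not full, lying in $\Delta$. Then no phase in $\Delta$ is full, which is condition~\ref{it:slow} of Lemma~\ref{lem:insert}. If the $j$th phase is the last one before $\Delta$, then $d_{j+1} \preceq d(U,\Delta)$ by \eqref{eq:below}, and so $d(U,\Delta) \not\preceq d_j$ as $C$ is reduced. The same argument applies on the right, so condition~\ref{it:nbr} holds. The lemma gives a reduced cell of larger type with fewer phases that are not full.

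By induction, the type of any reduced cell is at most that of a reduced cell whose phases are all full. Such a cell has at most one phase in each component, so only finitely many types arise in this way. There is at least one, as a cell may have no phases. Take such a cell of largest type and replace each $N_i$ by $M_{q_i}$. By Lemma~\ref{lem:dense}, this changes each $D_i$ only by a finite index, so the cell remains reduced and keeps its type.
\end{proof}

\begin{ex} \label{ex:two}
In Example~\ref{ex:one}, the words $x \, x^* \, y \, y^* \, x \, x^* \cdots$ with $r$ starred factors form a reduced cell of type $(1,\ldots,1)$, since the cyclic groups of consecutive phases intersect trivially. Hence the number of phases in a reduced cell is not bounded. The words $x \, x^* \, y \, M_{q_y}$ form a cell of type $(3,1)$ with values in $F(x,y)$. It is not reduced, as $(\langle x \rangle,1) \preceq (F(x,y),3)$. On the other hand, $x \, M_{q_x} \, z \, z^*$ is a reduced cell of type $(3,1)$.
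\end{ex}

\section{A dimension associated to a rational subset} \label{sec:dim}

We now show that $\delta(\fA)$ depends only on the set described by $\fA$, and that it is invariant under translations on both sides. Both facts follow from the next proposition.

\begin{prop} \label{prop:translate}
Let $C$ be a saturated reduced cell in an automaton $\fA$, let $a,b \in G$, and let $\fB$ be an automaton for a rational set containing $a\ov{C}b$. Then there is a reduced cell $C'$ in $\fB$ of the same type as $C$, with $\ov{C'} \subseteq a\ov{C}b$.
\end{prop}

\begin{proof}
We use the notation of Definition~\ref{defn:cell} for $C$, and take $\kappa$ from Lemma~\ref{lem:ft}. Define a finite directed graph $\Pi$ as follows. Its vertices are the triples $(q,q',h)$, where $q$ and $q'$ are states of $\fA$ and $\fB$ respectively, and $|h|_Y \leq \kappa$. For $y,y' \in Y$ there is an edge labelled $(y,y')$ from $(q,q',h)$ to $(q \cdot y, \, q' \cdot y', \, (y')^{-1}hy)$, provided that both transitions are defined and the last triple is a vertex. Let $m$ be the number of vertices of $\Pi$.

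Each closed path at a vertex $\pi = (q,q',h)$ is labelled by a pair of words $(W,W')$ with
\begin{equation} \label{eq:conj}
|W'| = |W| \qquad \text{and} \qquad \ov{W'} = h \ov{W} h^{-1}.
\end{equation}
Let $N_\pi$ and $N'_\pi$ be the sets of first and second entries of these pairs. Either both contain only the empty word, or they are loop monoids contained in $M_q$ and $M_{q'}$ respectively. In the latter case evaluation is injective on both. So \eqref{eq:conj} defines a length-preserving bijection $N_\pi \to N'_\pi$, and $\lambda(N_\pi) = \lambda(N'_\pi)$. Call $\pi$ \emph{good} if $N_\pi$ is a loop monoid which is dense in $M_q$.

We first find a word of $C$ that passes through a good vertex in every phase. Fix $i$. For each vertex $\pi$ with first entry $q_i$ that is not good, choose $W_\pi \in M_{q_i}$ such that $M_{q_i} W_\pi M_{q_i} \cap N_\pi = \varnothing$. Let $Z_i \in M_{q_i}$ be the product of all these words and of one further non-empty word of $M_{q_i}$. Then a vertex $\pi$ with first entry $q_i$ is good as soon as $N_\pi$ contains a positive power of $Z_i$.

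Let $R$ be the word of $C$ obtained by inserting $Z_i^{m+\kappa}$ at position $t_i$ for each $i$, and let $k_i \in D_i$ be the corresponding elements in \eqref{eq:value}. Let $V \in \cL$ have value $a\ov{R}b$; it is accepted by $\fB$. By Lemma~\ref{lem:ft}, the triples
\[
\Big( q_R(t), \, q_V(t), \, \ov{V(t)}^{-1} a \ov{R(t)} \Big), \qquad 0 \leq t \leq \min\{|R|,|V|\},
\]
form a path in $\Pi$. Consider the $m+1$ times at which $R$ has read exactly $Z_i^j$ from its $i$th inserted block, for $0 \leq j \leq m$. All of them are at most $|R|-\kappa \leq |V|$. At two of them the path is at the same vertex $\pi_i = (q_i,q_i',h_i)$, which is therefore good. Let $s_i$ be the earlier of these two times.

Let $C'$ be the cell in $\fB$ with base word $V$ and phases $(s_i,N'_{\pi_i})$. By Lemma~\ref{lem:dense},
\[
\lambda(N'_{\pi_i}) = \lambda(N_{\pi_i}) = \lambda(M_{q_i}) = \lambda_i,
\]
so $C'$ has the same type as $C$. Since $\ov{V(s_i)} h_i = a\ov{R(s_i)}$, corresponding words $W \in N_{\pi_i}$ and $W' \in N'_{\pi_i}$ satisfy
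\begin{equation} \label{eq:match}
\ov{V(s_i)} \, \ov{W'} \, \ov{V(s_i)}^{-1} = a \, \ov{R(s_i)} \, \ov{W} \, \ov{R(s_i)}^{-1} a^{-1}.
\end{equation}
By \eqref{eq:value} and \eqref{eq:match}, every word of $C'$ has value $a\ov{R'}b$, where $R'$ is obtained from $R$ by inserting words of the monoids $N_{\pi_i}$ at the positions $s_i$. As $C$ is saturated, $R'$ is a word of $C$. Hence $\ov{C'} \subseteq a\ov{C}b$.

It remains to check that $C'$ is reduced. Let $D_i'$ be the subgroup in the direction of its $i$th phase, and put $c_i := ak_1 \cdots k_{i-1}$. We have $a\ov{R(s_i)} = c_i \ov{U(t_i)} \, \ov{Z_i}^{\,j}$ for some $j$, and $\ov{Z_i} \in \gp{M_{q_i}}$. So \eqref{eq:match} and Lemma~\ref{lem:dense} show that $D_i'$ is a subgroup of finite index in $c_iD_ic_i^{-1}$. Now $c_{i+1} = c_ik_i$ with $k_i \in D_i$. Therefore $D_i'$ and $D_{i+1}'$ have finite index in
\[
c_{i+1} D_i c_{i+1}^{-1} \qquad \text{and} \qquad c_{i+1} D_{i+1} c_{i+1}^{-1}
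\]
respectively. The growth rates are unchanged and $d_i,d_{i+1}$ are incomparable, so the corresponding directions of $C'$ are incomparable too.
\end{proof}

Taking $a = b = 1$ and using Proposition~\ref{prop:max}, we see that $\delta(\fA) = \delta(\fB)$ for any two automata for the same set.

\begin{defn}
The \emph{dimension} of a non-empty rational set $X \subseteq G$ is $\delta(X) := \delta(\fA)$, where $\fA$ is any automaton for $X$.
\end{defn}

\begin{prop} \label{prop:dim}
Let $X,X' \subseteq G$ be non-empty rational sets.
\begin{enumerate}
\item \label{it:mono} If $X \subseteq X'$, then $\delta(X) \leq \delta(X')$.
\item \label{it:inv} $\delta(aXb) = \delta(X)$ for all $a,b \in G$.
\item \label{it:union} $\delta(X \cup X') = \max\{\delta(X),\delta(X')\}$.
\end{enumerate}
\end{prop}

\begin{proof}
By Propositions~\ref{prop:max} and~\ref{prop:translate}, an inclusion $aXb \subseteq X'$ implies $\delta(X) \leq \delta(X')$. This gives \ref{it:mono}, and applying it twice gives \ref{it:inv}.

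For \ref{it:union}, the product construction yields an automaton for $X \cup X'$ in which the final state of an accepted word determines whether its value lies in $X$. Take a saturated reduced cell $C$ of type $\delta(X \cup X')$ in this automaton. All words of $C$ end at the same state, so $\ov{C} \subseteq X$ or $\ov{C} \subseteq X'$. Proposition~\ref{prop:translate} now gives $\delta(X \cup X') \leq \max\{\delta(X),\delta(X')\}$. The reverse inequality follows from \ref{it:mono}.
\end{proof}

\begin{rmk}
If $X$ is a free abelian subgroup, then $\cL_X$ has polynomial growth and every non-trivial component is a single circuit. Saturated cells then have the form $U_0V_1^*U_1 \cdots V_r^*U_r$. These are the expressions that give the simplices of \cite{neumann-shapiro} and the polyhedral cones of \cite{valiunas}. Equation~\eqref{eq:conj}, where the bounded error of Lemma~\ref{lem:ft} disappears on loops, is the counterpart of the conjugation invariance of the polyhedral function in \cite[Proposition~5.1]{valiunas}.
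\end{rmk}

\begin{ex}
In Example~\ref{ex:one}, the rational subgroups $\langle z \rangle$, $\langle x,z \rangle$, $F(x,y)$ and $G$ have dimensions $(1) < (1,1) < (3) < (3,1)$ respectively. Thus $\delta$ distinguishes $F(x,y)$ from $G$. The second cell of Example~\ref{ex:two} shows why only reduced cells may be counted.
\end{ex}

\section{The proof of Theorem~\ref{thm:main}} \label{sec:proof}

We must show that $\delta$ drops on passing from $H$ to a subgroup $K$ of infinite index. To do so, we translate a largest cell of $K$ into a distant coset $Kx \subseteq H$. The path to that coset has to cross a component whose loops lead away from $K$, and this component supplies a new phase. The following lemma produces the component.

\begin{lem} \label{lem:cosets}
Let $\fA$ be an automaton and let $K \leq G$. Let $\mathcal{V}$ be the set of accepted words $V$ such that $D(V,\Delta) \lev K$ for every non-trivial component $\Delta$ visited by $V$. Then there are only finitely many cosets $K\ov{V}$ with $V \in \mathcal{V}$.
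\end{lem}

\begin{proof}
Let $\mathcal{P}_j$ be the set of pairs $\big( K\ov{V(t)},q_V(t) \big)$, where $V \in \mathcal{V}$ and $q_V(t)$ lies in the $j$th component visited by $V$, counting trivial components too. A path visits at most $m$ components, where $m$ is the number of states. So it suffices to prove, by induction on $j$, that $\mathcal{P}_j$ is finite.

Let $t_0$ be the time at which $V \in \mathcal{V}$ enters its $j$th component $\Delta$, and let $(E,q)$ be the pair at that time. There are finitely many possibilities for $(E,q)$: for $j = 1$ there is just one, and for $j > 1$ it is obtained from an element of $\mathcal{P}_{j-1}$ by reading one letter. If $\Delta$ is trivial, then $V$ contributes no other pair to $\mathcal{P}_j$.

Suppose that $\Delta$ is non-trivial. The stabiliser of $E$ under right multiplication is $\ov{V(t_0)}^{-1} K \ov{V(t_0)}$. So the condition $D(V,\Delta) \lev K$ says that the orbit of $E$ under $\gp{M_q}$ is finite. If $q_V(t) \in \Delta$, write $V(t) = V(t_0)W$. Then $WS \in M_q$ for some word $S$ with $|S| < m$, and so $K\ov{V(t)} \, \ov{S}$ lies in this orbit. For each $(E,q)$, this leaves only finitely many possibilities for $K\ov{V(t)}$.
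\end{proof}

\begin{prop} \label{prop:strict}
Let $K \leq H \leq G$ be rational subgroups. Then $\delta(K) = \delta(H)$ if and only if $K$ has finite index in $H$.
\end{prop}

\begin{proof}
If the index is finite, then $H$ is a finite union of translates of $K$, and $\delta(H) = \delta(K)$ by Proposition~\ref{prop:dim}.

Suppose that the index is infinite, and let $\fA$ be an automaton for $H$. By Lemma~\ref{lem:cosets}, there is $x \in H$ such that $Kx$ contains the value of no word of $\mathcal{V}$. Take a saturated reduced cell of type $\delta(K)$ in an automaton for $K$, and apply Proposition~\ref{prop:translate} with $a = 1$ and $b = x$. We obtain a reduced cell $C$ in $\fA$ of type $\delta(K)$ with $\ov{C} \subseteq Kx$. Let $V$ be its base word, and let $d_i = (D_i,\lambda_i)$ be its directions.

Inserting a word in the $i$th phase alone gives the value $k_i\ov{V}$, in the notation of \eqref{eq:value}. Both $\ov{V}$ and $k_i\ov{V}$ lie in $Kx$, so $k_i \in K$. Such elements generate $D_i$, and hence $D_i \leq K$ for all $i$.

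Since $V \notin \mathcal{V}$, the word $V$ visits a non-trivial component $\Delta$ for which $D(V,\Delta) \lev K$ fails. Then $D(V,\Delta) \lev D_i$ fails for every $i$, so $d(V,\Delta) \not\preceq d_i$ for every $i$. This gives condition~\ref{it:nbr} of Lemma~\ref{lem:insert}. Together with \eqref{eq:below}, it also shows that every phase lying in $\Delta$ has growth rate smaller than $\lambda(\Delta)$, which is condition~\ref{it:slow}. So $\fA$ contains a reduced cell of type strictly larger than $\delta(K)$. That is, $\delta(H) > \delta(K)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
After passing to a sublanguage, we may assume that $(Y,\cL)$ has uniqueness. The subgroup $H$ is still quasiconvex, so it is rational by Theorem~\ref{thm:gs}. Hence $gHg^{-1}$ and $K := H \cap gHg^{-1}$ are rational as well. Since $K$ has finite index in $gHg^{-1}$, Propositions~\ref{prop:strict} and~\ref{prop:dim}\ref{it:inv} give
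\[
\delta(K) = \delta(gHg^{-1}) = \delta(H).
\]
By Proposition~\ref{prop:strict} again, $K$ has finite index in $H$.
\end{proof}

\end{document}
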